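# An integral Loday–Quillen–Tsygan theorem, and the cohomology of reductive Lie algebras in good characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Loday–Quillen–Tsygan theorem over every commutative ring and in all degrees, for the Chevalley–Eilenberg complex formed with homotopy orbits. For ordinary Lie algebra homology in characteristic $p$, we show that the classical formula holds through degree $2p-2$, and we compute its failure in degree $2p-1$. We also identify the cohomology of reductive Lie algebras, in all degrees and every good characteristic, with coherent cohomology of one partial flag variety. For $\mathfrak{gl}_n$ the answer is the Betti table of the variety $\{x^p=0\}$.

## 1. Introduction

Welte [W] asks what becomes of Whitehead's lemma for root-graded Lie algebras over an arbitrary commutative ring. In degree 2 the answer has two ingredients. One is the cyclic homology of the coordinate algebra, in weight zero. The other consists of torsion classes in nonzero weights, van der Kallen's *degenerate sums*. We treat the question in higher degrees for the two basic families: matrix Lie algebras, and Lie algebras of reductive groups.

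Throughout, $k$ is a commutative ring and $A$ is a unital associative $k$-algebra. Put $\mathfrak{gl}(A)=\bigcup_n\mathfrak{gl}_n(A)$. Let $\mathfrak{sl}(A)$ be the kernel of the trace $\mathfrak{gl}(A)\to HC_0(A)=A/[A,A]$. Let $CC(A)$ be the total complex of the cyclic bicomplex [L, §2.1].

### Previous results

* **Degree 2.** Van der Kallen [vdK] determined the universal central extensions of Chevalley Lie algebras. Kassel and Loday [KL] proved $H_2(\mathfrak{sl}_n(A))=HC_1(A)$ for $n\ge5$. Gao–Shang [GS] and Welte [W] treated $n=3,4$, where six degenerate sums appear.
* **Matrices.** For $k\supset\mathbb Q$, Loday–Quillen [LQ] and Tsygan [T] proved that $H_*(\mathfrak{gl}(A))$ is free graded-commutative on $HC_{*-1}(A)$. Rüschoff [R] develops integral analogues of related results in low dimensions. I know of no earlier all-degree statement outside characteristic zero, and no determination of the exact range of validity in characteristic $p$.
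* **Reductive Lie algebras.** Let $h$ be the Coxeter number. The cohomology of the Frobenius kernel is known for $p>h$ [AJ, FP]. Friedlander and Parshall [FP] showed that $H^*(\mathfrak g,k)$ is the usual exterior algebra for $p>3h-3$. Below $h$, Bendel, Nakano, Parshall and Pillen [BNPP] treat small quantum groups and, under vanishing hypotheses, Frobenius kernels. For ordinary Lie algebra cohomology with $p<h$, I know only low-degree and low-rank computations.

### New results

For a complex $X$ put $\operatorname{Sym}^hX=\bigoplus_{c\ge0}(X^{\otimes c})_{h\Sigma_c}$. The subscript denotes homotopy orbits, that is, the tensor product over $\mathbb Z[\Sigma_c]$ with a free resolution of $\mathbb Z$.

Replacing $\Lambda^d\mathfrak g$ by $(\mathfrak g[1]^{\otimes d})_{h\Sigma_d}$ in the Chevalley–Eilenberg complex $C(\mathfrak g)$ gives a complex $C^h(\mathfrak g)$, defined in §2, with homology $H^h_*(\mathfrak g)$. This is the form of Lie algebra homology used for spectral Lie algebras (compare [BHK]), though we need nothing from that theory. It agrees with $H_*(\mathfrak g)$ when $k\supset\mathbb Q$.

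**Theorem A.** *For every $k$ and $A$ there is a natural zigzag of quasi-isomorphisms*
$$C^h(\mathfrak{gl}(A))\simeq\operatorname{Sym}^h\big(CC(A)[1]\big).$$
*Moreover, $H^h_d(\mathfrak{gl}_n(A))\to H^h_d(\mathfrak{gl}(A))$ is an isomorphism for $n\ge4d+4$.*

For example, Snaith's splitting then gives $H^h_*(\mathfrak{gl}(\mathbb Z))\cong H_*(Q(\Sigma\,\mathbb{CP}^\infty_+);\mathbb Z)$.

The next theorem concerns ordinary homology. We write $(-)^{(1)}$ for the Frobenius twist.

**Theorem B.** *Let $p$ be a prime.*

*(a) If $(p-1)!$ is invertible in $k$ and $A$ is flat over $k$, then $H_d(\mathfrak{gl}(A))\cong H_d(\operatorname{Sym}^h(CC(A)[1]))$ for $d\le 2p-3$.*

*(b) Let $k$ be a field of characteristic $p$. Put $V_i=HC_{i-1}(A)$ in degree $i$, and $\mathsf S=\Lambda(V_{\rm odd})\otimes\operatorname{Sym}(V_{\rm even})$. Then $H_d(\mathfrak{gl}(A))\cong\mathsf S_d$ for $d\le2p-2$, and there is an exact sequence*
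$$0\to\mathsf S_{2p-1}\to H_{2p-1}(\mathfrak{gl}(A))\to\mathfrak{sl}(A)^{(1)}\to0 .$$

Thus degenerate weights survive in infinite rank. The first are $p(\varepsilon_i-\varepsilon_j)$, in degree $2p-1$. For finite-dimensional $A\ne0$, both the classical formula and homological stability fail in that degree.

For reductive groups we determine all degrees in all ranks. Let $k$ be algebraically closed of characteristic $p$. Let $G$ be connected reductive with simply connected derived group, and let $\mathfrak g=\operatorname{Lie}G$. Assume $p$ is good for $G$; in type $A$ this is no restriction.

Let $\mathbb X,\Phi,W$ be the character lattice, root system and Weyl group. Fix $\rho\in\mathbb X$ with $\langle\rho,\alpha^\vee\rangle=1$ for all simple $\alpha$, and write $v\cdot0=v\rho-\rho$. There are $w\in W$ and a set $J$ of simple roots such that $w\rho$ is $J$-dominant and
$$\Phi_J=\{\alpha\in\Phi:\langle w\rho,\alpha^\vee\rangle\in p\mathbb Z\}$$
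(see §5.1). Let $P=LU$ be the parabolic subgroup that contains the negative root subgroups and has Levi root system $\Phi_J$. Put $\mathfrak u=\operatorname{Lie}U$ and
$$\Omega=\{v\in W:\ v\rho\text{ is }J\text{-dominant},\ v\rho\equiv w\rho\bmod p\mathbb X\}.$$
Choose $\lambda\equiv w\cdot0\bmod p\mathbb X$ with $\langle\lambda,\alpha^\vee\rangle=p-1$ for $\alpha\in J$. For $v\in\Omega$, let $N_v$ be the simple $L$-module of highest weight $\nu_v=(v\cdot0-\lambda)/p$. We identify $P$-modules with vector bundles on $G/P$.

**Theorem C.** *For every $d$, the $G$-module $H^d(\mathfrak g,k)$ has a filtration with associated graded module*
$$\bigoplus_{v\in\Omega}\ \bigoplus_{i+j=d+\ell(w)-\ell(v)}H^i\big(G/P,\ \Lambda^j(\mathfrak g/\mathfrak u)^*\otimes N_v^*\otimes N_w\big)^{(1)}.$$

**Corollary D.** *Let $n$ and $p$ be arbitrary, and let $\mathcal N\subset\mathfrak{gl}_n$ be the reduced variety $\{x:x^p=0\}$. Then*
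$$\operatorname{gr}H^d(\mathfrak{gl}_n,k)\cong\bigoplus_{2j-i=d}\operatorname{Tor}^{k[\mathfrak{gl}_n]}_i(k[\mathcal N],k)_j^{(1)}.$$
*The homology of the Lie ring $\mathfrak{gl}_n(\mathbb Z)$ has $p$-torsion if and only if $p<n$.*

We do not treat bad primes in Theorem C. For general $A$ we do not compute ordinary homology above degree $2p-1$.

**Sources of the methods.** The filtration in §3 is an integral substitute for the decomposition into traceless tensors used in characteristic zero [H, D]. The choice of $P$ and the use of its Steinberg module come from [BNPP]. Section 5.2 adapts the Azumaya splitting of Bezrukavnikov, Mirković and Rumynin [BMR]. For $P$ a Borel subgroup and $p>h+1$, the cohomology of $\Lambda^j(\mathfrak g/\mathfrak u)^*$ also appears in work of Dotto and Le Hung on $p$-adic groups [DL].

## 2. The complex $C^h$

We use the Koszul sign rule throughout. A *free resolution* on a category is a functor $F$ to nonnegatively graded complexes of abelian groups, with a natural quasi-isomorphism $F\to\mathbb Z$, such that each $F(S)$ consists of free $\mathbb Z[\operatorname{Aut}S]$-modules.

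The category of finite sets and surjections has one. Let $\operatorname{Ord}(S)$ be the set of total orders on $S$. A surjection pushes an order forward by comparing the least elements of its fibres, and this is functorial. Let $F(S)$ be the normalized chain complex of the contractible simplicial set with $q$-simplices $\operatorname{Ord}(S)^{q+1}$.

The bracket of a Lie algebra $\mathfrak g$ is a graded-symmetric map $\mathrm{br}:\mathfrak g[1]^{\otimes2}\to\mathfrak g[1]$ of degree $-1$. For $s\ne t$ in $S$, let $\pi_{st}$ be the surjection identifying $s$ and $t$. Define
$$C^h(\mathfrak g)=\bigoplus_{d\ge0}\big(F(\{1,\dots,d\})\otimes\mathfrak g[1]^{\otimes d}\big)_{\Sigma_d},\qquad\partial=\partial_F+\sum_{\{s,t\}}F(\pi_{st})\otimes\mathrm{br}_{st}.$$
The two parts of $\partial$ anticommute. In the square of the second part, terms from disjoint pairs cancel because $\mathrm{br}$ is odd, and terms from triples cancel by the Jacobi identity. So $\partial^2=0$. We call $d$ the *arity*. The augmentation of $F$ gives a surjective chain map $\epsilon:C^h(\mathfrak g)\to C(\mathfrak g)$.

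The choice of $F$ does not matter. If $F'$ is another free resolution, the maps $F\leftarrow F\otimes F'\to F'$ are equivariant homotopy equivalences on each object. Filtering by arity shows that they induce quasi-isomorphisms.

## 3. Proof of Theorem A

### 3.1 Graph complexes

Let $\mathcal G_{a,c}$ be the category of graphs that are disjoint unions of $a$ numbered directed paths and $c$ numbered directed cycles, each with at least one vertex. Morphisms are the cellular maps generated by isomorphisms and by contractions of non-loop edges.

Let $\mu:A[1]^{\otimes2}\to A[1]$ be the product, of degree $-1$. For a free resolution $E$ on $\mathcal G_{a,c}$, put
$$Y_{a,c}(E)=\bigoplus_{[\Gamma]}\big(E(\Gamma)\otimes A[1]^{\otimes\operatorname{Vert}\Gamma}\big)_{\operatorname{Aut}\Gamma},\qquad\partial=\partial_E+\sum_{e\text{ not a loop}}E(\Gamma\to\Gamma/e)\otimes\mu_e .$$
Here $\mu_e$ multiplies the labels at the two ends of $e$. Associativity gives $\partial^2=0$. We regard $F$ as a free resolution on $\mathcal G_{a,c}$ through the vertex set. The group $\Sigma_a\times\Sigma_c$ acts on $Y_{a,c}(F)$ by renumbering.

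Let $\mathrm{Bar}=Y_{1,0}(\mathbb Z)=(\bigoplus_{m\ge1}A[1]^{\otimes m},b')$. This is the bar complex, which is contractible because $A$ is unital.

**Lemma 1.** *For every $\mathbb Z$-free $\Sigma_a$-module $K$ there is a natural zigzag of quasi-isomorphisms*
$$\big(K\otimes Y_{a,c}(F)\big)_{\Sigma_a\times\Sigma_c}\simeq\big(K\otimes\mathrm{Bar}^{\otimes a}\otimes CC(A)[1]^{\otimes c}\big)_{h(\Sigma_a\times\Sigma_c)}.$$

*Proof.* For a directed cycle $\Gamma$, splice the cellular chain complex of the circle with itself:
$$E^{\circ}(\Gamma)=\big(\cdots\to C_1\xrightarrow{\partial}C_0\xrightarrow{N}C_1\xrightarrow{\partial}C_0\big).$$
Here $N$ sends each vertex to the sum of all edges. This is a free resolution on $\mathcal G_{0,1}$.

An element of $Y_{0,1}(E^\circ)$ is a labelled cycle with a marked vertex or a marked edge. Read the labels starting at the marked vertex, or at the head of the marked edge. With a marked vertex, edge contraction is the Hochschild differential $b$. With a marked edge it is $-b'$, since contracting the marked edge gives zero. The maps $\partial$ and $N$ become $1-t$ and the cyclic norm. Hence $Y_{0,1}(E^\circ)=CC(A)[1]$.

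On $\mathcal G_{a,c}$, let $E'$ be the tensor product of the complexes $E^\circ$ of the cycles. Then
$$Y_{a,c}(E')=\mathrm{Bar}^{\otimes a}\otimes CC(A)[1]^{\otimes c}.$$
As in §2, the maps $Y_{a,c}(F)\leftarrow Y_{a,c}(F\otimes E')\to Y_{a,c}(E')$ are equivariant quasi-isomorphisms.

It remains to compare orbits with homotopy orbits. For an unnumbered graph $\bar\Gamma$, the corresponding summand of $Y_{a,c}(F)$ is
$$\big(\mathbb Z[\text{numberings}]\otimes F(\operatorname{Vert}\bar\Gamma)\otimes A[1]^{\otimes\operatorname{Vert}\bar\Gamma}\big)_{\operatorname{Aut}\bar\Gamma}.$$
The second factor is free over $\operatorname{Aut}\bar\Gamma$, and the first is free over $\Sigma_a\times\Sigma_c$. So $Y_{a,c}(F)$ is, in each degree, induced from the trivial subgroup of $\Sigma_a\times\Sigma_c$. The same then holds for $K\otimes Y_{a,c}(F)$, so its orbits compute its homotopy orbits. ∎

### 3.2 The trace filtration

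Let $\mathfrak m=\mathfrak{gl}_n(\mathbb Z)$, with $n\le\infty$. A *graph on* a finite set $S$ is a set $\sigma$ of directed edges, loops allowed, with at most one edge entering and at most one leaving each vertex. Its components are paths and cycles. Let $\operatorname{Pa}\sigma$ be its set of paths, so that $|\operatorname{Pa}\sigma|=|S|-|\sigma|$.

Define $c_\sigma:\mathfrak m^{\otimes S}\to\mathfrak m^{\otimes\operatorname{Pa}\sigma}$ by multiplying along each path and taking the trace of the product around each cycle. Graphs $\sigma'\supset\sigma$ correspond bijectively to graphs $\tau$ on $\operatorname{Pa}\sigma$, and then
$$c_{\sigma'}=c_\tau c_\sigma.\tag{1}$$
Put
$$\mathrm{Fil}^a\mathfrak m^{\otimes S}=\bigcap_{|\operatorname{Pa}\sigma|<a}\ker c_\sigma,\qquad K_I=\bigcap_{\tau\ne\varnothing}\ker c_\tau\subset\mathfrak m^{\otimes I}.$$
In particular $K_\varnothing=\mathbb Z$. By (1), the maps $c_\sigma$ define an injection
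$$\operatorname{gr}^a\mathfrak m^{\otimes S}\to\bigoplus_{|\operatorname{Pa}\sigma|=a}K_{\operatorname{Pa}\sigma}.\tag{2}$$
So the graded pieces are free abelian groups.

**Lemma 2.** *The map (2) is bijective if $n\ge4|S|$.*

*Proof.* First, $K_a=K_{\{1,\dots,a\}}$ is spanned by tensors that each involve at most $4a$ matrix indices. This is needed only for finite $n$. For $a\ge1$, as $n$ varies, $K_a$ is the kernel of the one-edge contractions. These map an FI-module generated in degree $\le2a$ to a free FI-module generated in degree $\le2a-2$. By [CE, Corollary B], such a kernel is generated in degree at most $2a+(2a-2)+1$.

Fix $\sigma$ with $a$ paths, and such a tensor $y\in K_{\operatorname{Pa}\sigma}$. Choose distinct indices $i_e$, for $e\in\sigma$, that do not occur in $y$. This is possible because $4a+|S|-a\le n$. In each monomial of $y$, replace the matrix unit $E_{ij}$ on a path with edges $e_1,\dots,e_r$ by
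$$E_{i,i_{e_1}}\otimes E_{i_{e_1},i_{e_2}}\otimes\cdots\otimes E_{i_{e_r},j}.$$
Fill the cycles in the same way, using the new indices. The result $\tilde y$ satisfies $c_\sigma\tilde y=y$.

Let $\sigma'\ne\sigma$ have at most $a$ paths. Then $\sigma'$ contains an edge $s\to t$ not in $\sigma$. We claim that contraction along this edge kills $\tilde y$.

* If an edge of $\sigma$ leaves $s$ or enters $t$, the contraction pairs a new index with a different index.
* Otherwise it joins the end of a path to the start of a path, and it vanishes because $y\in K_{\operatorname{Pa}\sigma}$.

By (1), $c_{\sigma'}\tilde y=0$. So $\tilde y$ lies in $\mathrm{Fil}^a$ and maps to $y$ under (2). ∎

### 3.3 Conclusion

We have $\mathfrak{gl}_n(A)[1]^{\otimes S}=\mathfrak m^{\otimes S}\otimes A[1]^{\otimes S}$, and
$$\mathrm{br}_{st}=c_{s\to t}\otimes\mu_{s\to t}+c_{t\to s}\otimes\mu_{t\to s}.$$
By (1), $c_{s\to t}$ preserves $\mathrm{Fil}^a$. In the coordinates (2), it maps the $\sigma$-component identically to the $\sigma/(s\to t)$-component if $(s\to t)\in\sigma$. It kills the other components.

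Thus $C^h(\mathfrak{gl}_n(A))$ is a filtered complex, and the filtration is finite in each degree. The filtration of $\mathfrak m^{\otimes S}$ is $\mathbb Z$-split, and the functor $(F(S)\otimes-)_{\operatorname{Aut}S}$ is exact. So Lemma 2 gives, in degrees $\le n/4$, an isomorphism of complexes
$$\operatorname{gr}^aC^h(\mathfrak{gl}_n(A))\cong\bigoplus_{c\ge0}\big(K_a\otimes Y_{a,c}(F)\big)_{\Sigma_a\times\Sigma_c}.$$

By Lemma 1, the right side is acyclic for $a\ge1$. For $a=0$ it is independent of $n$ and quasi-isomorphic to $\operatorname{Sym}^h(CC(A)[1])$. Hence the projection to $\operatorname{gr}^0$ identifies $H_d^h(\mathfrak{gl}_n(A))$ with $H_d(\operatorname{Sym}^h(CC(A)[1]))$ whenever $n\ge4d+4$, compatibly in $n$. This includes $n=\infty$ and proves Theorem A. ∎

## 4. Proof of Theorem B

Let $\mathcal K(\mathfrak g)=\ker\epsilon$, filtered by arity. Its associated graded complex is the kernel of $\operatorname{Sym}^h(\mathfrak g[1])\to\Lambda\mathfrak g$, which depends only on the module $\mathfrak g$.

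We use the homology of free $E_\infty$-algebras [CLM, I, §§1, 4]. Over a field of characteristic $r>0$, the algebra $H_*(\operatorname{Sym}^h(\mathfrak g[1]))$ is free graded-commutative (polynomial if $r=2$). Its generators are $\mathfrak g[1]$ and certain iterated Dyer–Lashof operations on its elements. The operations are additive and Frobenius-semilinear. They multiply arity by $r$ and degree by at least $r$.

For $x$ of degree 1 and $r$ odd, the lowest operations are $\beta Q^1x$ and $Q^1x$, of degrees $2r-2$ and $2r-1$. For $r=2$ their role is played by $x^2$ and $Q^2x$. All others have larger degree. Therefore, naturally in $\mathfrak g$,
$$H_j(\operatorname{gr}\mathcal K)=\begin{cases}0&j<2r-2,\\ \mathfrak g^{(1)}&j=2r-2\quad(\text{arity }r),\\ \mathfrak g^{(1)}\oplus(\mathfrak g^{(1)}\otimes\mathfrak g)&j=2r-1\quad(\text{arities }r,\ r+1).\end{cases}\tag{3}$$

**Proof of (a).** By Theorem A it suffices to show that $\operatorname{gr}\mathcal K$ is exact below degree $2p-2$ for every flat module $\mathfrak g$. By Lazard's theorem we may take $\mathfrak g$ finite free. The complex then arises by base change from a nonnegatively graded complex of finite free $\mathbb Z[1/(p-1)!]$-modules. By (3), its reduction modulo each prime $r\ge p$ is exact below degree $2p-2$. So it is split exact in that range. ∎

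**Proof of (b).** We use (3) with $r=p$.

*Step 1.* Consider the arity spectral sequence of $\mathcal K(\mathfrak g)$. The only possible differential from degree $2p-1$ to degree $2p-2$ is a natural map $\mathfrak g^{(1)}\otimes\mathfrak g\to\mathfrak g^{(1)}$.

This map is zero. By naturality it suffices to test $x^{(1)}\otimes y$ in the free Lie algebra on $x,y$. That class has word length $p+1$, while the target is concentrated in word lengths divisible by $p$.

So $H_{2p-2}\mathcal K(\mathfrak g)=\mathfrak g^{(1)}$, and there is a natural exact sequence
$$\mathfrak g^{(1)}\to H_{2p-1}\mathcal K(\mathfrak g)\to R(\mathfrak g)\to0,\tag{4}$$
where $R(\mathfrak g)$ is a quotient of $\mathfrak g^{(1)}\otimes\mathfrak g$.

If $\mathfrak g$ is abelian, the complexes are graded by arity. Then (4) is short exact, $R(\mathfrak g)=\mathfrak g^{(1)}\otimes\mathfrak g$, and $H_*\mathcal K(\mathfrak g)$ injects into $H^h_*(\mathfrak g)$.

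*Step 2.* Now let $\mathfrak g=\mathfrak{gl}(A)$, and let $\operatorname{tr}:\mathfrak g\to M=HC_0(A)$ be its abelianization. We claim that for $j\le2p-1$:

$(*)$ the map $H_j\mathcal K(\mathfrak g)\to H_j\mathcal K(M)$ is onto, and it has the same kernel as $H_j\mathcal K(\mathfrak g)\to H^h_j(\mathfrak g)$.

To check this we may extend scalars, so assume $k$ is infinite. Let $\Pi$ be the group generated by $GL(k)$ and the elementary matrices $1+E_{ij}a$, acting by conjugation.

The group $GL(k)$ acts trivially on $H^h_*(\mathfrak g)$, because it fixes the traces defining $\operatorname{gr}^0$ in §3. Its normal closure is $\Pi$, since $1+E_{il}a$ is the commutator of $1+E_{ij}a$ and $1+E_{jl}$ for distinct $i,j,l$. So $\Pi$ acts trivially on $H^h_*(\mathfrak g)$.

The $\Pi$-translates of the off-diagonal matrices span $\mathfrak{sl}(A)$, because
$$(1+E_{ij}a)\,E_{ji}b\,(1-E_{ij}a)=E_{ji}b+E_{ii}ab-E_{jj}ba-E_{ij}aba .$$
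For $i\ne j$, neither $(E_{ij}A)^{(1)}$ nor $\mathfrak g^{(1)}\otimes E_{ij}A$ has a zero weight for the diagonal torus. So both vanish in coinvariants. It follows that
$$(\mathfrak g^{(1)})_\Pi=M^{(1)},\qquad(\mathfrak g^{(1)}\otimes\mathfrak g)_\Pi=(\mathfrak g^{(1)}\otimes M)_\Pi=M^{(1)}\otimes M .$$
In particular $R(\mathfrak g)_\Pi\to R(M)$ is bijective.

Take coinvariants in (4) and compare with the short exact sequence for $M$. This gives $(H_j\mathcal K(\mathfrak g))_\Pi\cong H_j\mathcal K(M)$ for $j=2p-1$. For smaller $j$ the same statement is immediate. The map $H_j\mathcal K(\mathfrak g)\to H^h_j(\mathfrak g)$ factors through coinvariants, and $H_j\mathcal K(M)$ injects into $H^h_j(M)$. This proves $(*)$.

*Step 3.* Over a field, $CC(A)[1]\simeq M[1]\oplus V_{\ge2}$. So Theorem A gives
$$H^h_*(\mathfrak g)\cong H^h_*(M)\otimes H_*(\operatorname{Sym}^hV_{\ge2}).$$
Under this isomorphism, $\operatorname{tr}_*$ is the projection to $H^h_*(M)$. Indeed, on $\operatorname{gr}^0$ the trace keeps exactly the graphs whose cycles are all loops, and applies $A\to M$ to their labels.

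In degrees below $2p$, only tensor powers $c<p$ contribute to the second factor. There it therefore equals the subalgebra $\mathsf S'\subset\mathsf S$ generated by $V_{\ge2}$. Also $H^h_i(M)=\Lambda^iM$ for $i\le2p-3$. Hence, for $j\le2p-1$,
$$H^h_j(\mathfrak g)\cong H^h_j(M)\oplus\bigoplus_{i\ge2}\Lambda^{j-i}M\otimes\mathsf S'_i .$$

By $(*)$, the image of $H_j\mathcal K(\mathfrak g)$ projects isomorphically onto $\ker(H^h_j(M)\to\Lambda^jM)$. So the quotient of $H^h_j(\mathfrak g)$ by this image is isomorphic to $\mathsf S_j$. The long exact sequence of $\epsilon$ now gives
$$0\to\mathsf S_j\to H_j(\mathfrak g)\to\ker\big(H_{j-1}\mathcal K(\mathfrak g)\to H^h_{j-1}(\mathfrak g)\big)\to0 .$$
The last term vanishes for $j\le2p-2$. For $j=2p-1$, by $(*)$ it is $\ker(\mathfrak g^{(1)}\to M^{(1)})=\mathfrak{sl}(A)^{(1)}$. ∎

## 5. Proof of Theorem C

### 5.1 Weights

We first check that $w$ and $J$ exist. The coroots on which $\rho$ vanishes modulo $p$ form a closed subsystem $\Psi\subset\Phi^\vee$. As $p$ is good, $\mathbb Z\Phi^\vee/\mathbb Z\Psi$ has no $p$-torsion [SS, I.4]. Hence $\Psi=\Phi^\vee\cap\mathbb Q\Psi$, so some $w$ carries $\Psi$ to a standard Levi subsystem $\Phi_J^\vee$. Multiplying $w$ by an element of $W_J$ makes $w\rho$ $J$-dominant.

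Let $B\subset P$ be the negative Borel subgroup, with nilradical $\mathfrak n$. Fix a $W$-invariant Euclidean norm. We use three facts.

1. If $\eta$ is $I$-dominant and $\delta\ne0$ is a sum of simple roots in $I$, then $|\eta+\delta|>|\eta|$.
2. A regular $\eta\in\rho+\mathbb Z\Phi$ satisfies $|\eta|\ge|\rho|$, with equality only for $\eta\in W\rho$. This follows by applying fact 1 to $\rho$, since the dominant conjugate of $\eta$ is $\rho$ plus a sum of simple roots.
3. Every weight $\mu$ of $\Lambda\mathfrak n$ satisfies $|\mu+\rho|\le|\rho|$. The weight $v\cdot0$ occurs exactly once, in degree $\ell(v)$. It occurs in $\Lambda\mathfrak u$ if $v\rho$ is $J$-dominant [Ko].

**Lemma 3.** *For $v\in W$, we have $R\Gamma(G/B,v\cdot0)=k[-\ell(v)]$.*

*Proof.* Suppose $\mu\in\mathbb Z\Phi$ and $|\mu+\rho|<|\rho|$. By strong linkage [J, II.6.13], a composition factor of $H^*(G/B,\mu)$ would have dominant highest weight $\delta\in\mathbb Z\Phi$ with $|\delta+\rho|\le|\mu+\rho|$. This contradicts fact 2, so $\mu$ is acyclic.

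Now induct on length, starting from $R\Gamma(G/B,0)=k$. Let $\alpha$ be simple with $m=\langle v\rho,\alpha^\vee\rangle>0$. The derived inductions of $v\cdot0$ and $s_\alpha v\cdot0$ to the minimal parabolic $P_\alpha$ are, respectively, the induced module in degree 0 and the Weyl module in degree 1. Both have highest weight $v\cdot0$ [J, II.5.2].

The kernel and cokernel of the canonical map between these modules have weights $v\cdot0-j\alpha$ with $0<j<m$. These weights are acyclic by the first paragraph. So $R\Gamma(s_\alpha v\cdot0)=R\Gamma(v\cdot0)[-1]$. ∎

Let $\mathrm{St}$ be the simple $L$-module of highest weight $\lambda$. It is a Steinberg module twisted by a character. So it is simple and projective over the restricted enveloping algebra $u(\mathfrak l)$ of $\mathfrak l=\operatorname{Lie}L$ [J, II.10.2]. Let $e\in u(\mathfrak l)$ be its central idempotent, which is $L$-invariant.

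For a $P$-module $H$ killed by $\mathfrak u$, we have $eH=\mathrm{St}\otimes N^{(1)}$, where $N$ is the $P$-module with $N^{(1)}=\operatorname{Hom}_{\mathfrak l}(\mathrm{St},H)$. For $v\in\Omega$ put $E_v=\mathrm{St}\otimes N_v^{(1)}$. This is the simple module of highest weight $v\cdot0$.

**Lemma 4.**

*(a) The weights $\nu_v$, for $v\in\Omega$, are distinct modulo $\mathbb Z\Phi$.*

*(b) As $P$-modules, $eH_i(\mathfrak u,k)=\bigoplus_{v\in\Omega,\ \ell(v)=i}E_v$.*

*(c) $R\Gamma(G/P,E_w)=k[-\ell(w)]$.*

*Proof.* (a) Suppose $v\rho-v'\rho\in p\mathbb Z\Phi$. Then $v'v^{-1}$ is the linear part of an element of $W\ltimes p\mathbb Z\Phi$ fixing $v\rho$. This stabilizer is generated by reflections, and their roots lie in $\Phi_J$. So $v'\in W_Jv$, and $J$-dominance gives $v'=v$.

(b) Let $\mu$ be the highest weight of a simple $L$-module on which $e$ acts as 1. Then $\mu+\rho\equiv w\rho\bmod p\mathbb X$. So $\langle\mu+\rho,\alpha^\vee\rangle$ is nonzero modulo $p$ for $\alpha\notin\Phi_J$, and it is positive for $\alpha\in\Phi_J^+$. Thus $\mu+\rho$ is regular. By fact 2,
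$$\mu\in\mathbb Z\Phi\ \text{ and }\ |\mu+\rho|\le|\rho|\quad\Longrightarrow\quad\mu=v\cdot0\ \text{ for some }v\in\Omega.\tag{5}$$
By fact 3, all $L$-composition factors of $e\Lambda\mathfrak u$ are therefore among the $E_v$.

Conversely, let $v\in\Omega$. By facts 1 and 3, $v\cdot0$ is the highest weight of the composition factor of $\Lambda\mathfrak u$ that contains it. So $E_v$ occurs exactly once in the complex $\Lambda\mathfrak u$, in degree $\ell(v)$, and it survives to homology.

Thus $eH_i=\mathrm{St}\otimes N^{(1)}$, where $N$ has composition factors $N_v$ with $\ell(v)=i$, each once. By (a), decomposing $N$ by weights modulo $\mathbb Z\Phi$ splits it into these factors.

(c) The module $\operatorname{ind}_B^P(w\cdot0)$ has simple socle $E_w$, so $e$ acts on it as 1. By fact 1, any other composition factor would have highest weight $\mu$ with $|\mu+\rho|<|\rho|$. This contradicts (5). So the module equals $E_w$. Now apply Kempf vanishing for $L$ and Lemma 3. ∎

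### 5.2 Differential operators

Let $X=G/P$. Let $\mathfrak a$ be the bundle associated with $\mathfrak g/\mathfrak u$. It is the Atiyah Lie algebroid of the $L$-torsor $G/U\to X$. Let $\mathcal D$ be its enveloping algebra, which receives an algebra map from $U(\mathfrak g)$. Where the torsor is trivial, $\mathcal D=D_X\otimes U(\mathfrak l)$, with $D_X$ the sheaf of crystalline differential operators.

We view all sheaves on the Frobenius twist $X'$, and use primes for twisted bundles. We recall the following standard facts (see [BMR]).

* The elements $\xi^p-\xi^{[p]}$, for $\xi\in\mathfrak a$, generate over $\mathcal O_{X'}$ a central subalgebra $\mathcal Z=\operatorname{Sym}_{\mathcal O_{X'}}\mathfrak a'$. Over it, $\mathcal D$ is locally free of finite rank.
* Let $\mathcal I\subset\mathcal Z$ be the augmentation ideal. Locally, $\mathcal D/\mathcal I\mathcal D=\mathcal End_{\mathcal O_{X'}}(\mathcal O_X)\otimes u(\mathfrak l)$.
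* A $P$-module $H$ killed by $\mathfrak u$ defines a $\mathcal D$-module $\mathcal H$ killed by $\mathcal I$.

Write $\mathcal S,\mathcal E_v,\mathcal N_v$ for the bundles of $\mathrm{St},E_v,N_v$. Then $\mathcal E_v=\mathcal S\otimes_{\mathcal O_{X'}}\mathcal N_v'$. The idempotent $e$ defines a global central idempotent of $\mathcal D/\mathcal I\mathcal D$, which cuts out the factor $\mathcal End_{\mathcal O_{X'}}(\mathcal S)$.

**Lemma 5.** *The $i$-th homology sheaf of $\mathcal C=\mathcal D\otimes^L_{U(\mathfrak g)}k$ is the $\mathcal D$-module associated with $H_i(\mathfrak u,k)$.*

*Proof.* Let $\mathcal U=\mathcal O_X\otimes U(\mathfrak g)$ be the enveloping algebra of the action algebroid $\mathcal O_X\otimes\mathfrak g$. Let $\mathfrak u_X$ be the ideal of this algebroid associated with $\mathfrak u$. Then
$$\mathcal C=\mathcal D\otimes^L_{\mathcal U}\mathcal O_X,\qquad\mathcal D=\mathcal O_X\otimes_{U(\mathfrak u_X)}\mathcal U.$$
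By the Poincaré–Birkhoff–Witt theorem, $\mathcal U$ is locally free over $U(\mathfrak u_X)$. So the inclusion $z\mapsto1\otimes z$ of the Chevalley–Eilenberg complex $\Lambda\mathfrak u_X$ into $\mathcal C=\mathcal D\otimes\Lambda\mathfrak g$ is a quasi-isomorphism.

For a cycle $z$ and $\xi\in\mathfrak g$, we have $\partial(1\otimes\xi\wedge z)=\xi\otimes z-1\otimes[\xi,z]$. So $\mathfrak g$ acts on homology by the equivariant action. ∎

**Lemma 6.** *If $eH=0$, then $R\mathcal Hom_{\mathcal D}(\mathcal H,\mathcal E_w)=0$. For $v\in\Omega$,*
$$R\mathcal Hom_{\mathcal D}(\mathcal E_v,\mathcal E_w)\cong\bigoplus_j\big(\Lambda^j\mathfrak a^*\otimes\mathcal N_v^*\otimes\mathcal N_w\big)'[-j].$$
*The induced identification of cohomology sheaves is $G(k)$-equivariant.*

We do not claim that the splitting itself is equivariant.

*Proof.* Let hats denote $\mathcal I$-adic completion. The algebra $\hat{\mathcal D}$ is flat over $\mathcal D$, and our modules are killed by $\mathcal I$. So we may compute over $\hat{\mathcal D}$.

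The idempotent $e$ lifts locally to an idempotent $\hat e$ of $\hat{\mathcal D}$. The summands $\hat e\hat{\mathcal D}(1-\hat e)$ and $(1-\hat e)\hat{\mathcal D}\hat e$ vanish modulo $\mathcal I$, hence vanish. So the local lifts are central. They are therefore unique, and they glue. The resulting product decomposition of $\hat{\mathcal D}$ proves the first assertion.

Next we construct a locally projective $\hat{\mathcal D}$-module $\mathcal P$ with $\mathcal P/\mathcal I\mathcal P\cong\mathcal S$.

First replace $\lambda$ by $(p-1)\rho$, and write $\mathcal S_0,\hat e_0$ for the corresponding objects. The Andersen–Haboush theorem [J, II.3.18–3.19] identifies the Frobenius direct image of the line bundle $(p-1)\rho$ on $G/B$ with the trivial bundle on the Steinberg module $\mathrm{St}_G$. Pushing forward to $G/P$ gives
$$\mathcal S_0=\mathrm{St}_G\otimes\mathcal O_{X'},$$
with $\mathfrak g$ acting on the first factor.

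Choose an idempotent of $u(\mathfrak g)$ that acts on $\mathrm{St}_G$ with rank one. Lift it to an idempotent $\iota$ in the completion of $U(\mathfrak g)$ at the augmentation ideal of its $p$-centre. This completion maps to the global sections of $\hat{\mathcal D}$. So $\mathcal P_0=\hat{\mathcal D}\hat e_0\iota$ is a direct summand of $\hat{\mathcal D}$. Its reduction modulo $\mathcal I$ is
$$\mathcal End_{\mathcal O_{X'}}(\mathrm{St}_G\otimes\mathcal O_{X'})\,\iota\cong\mathcal S_0.$$

Now $\lambda-(p-1)\rho$ is a character of $L$. Let $\mathcal L$ be its line bundle. Since $\mathcal L$ has zero $p$-curvature, the functor $\mathcal L\otimes_{\mathcal O_X}-$ is locally the twist by a $\mathcal Z$-linear automorphism of $\mathcal D$. So $\mathcal P=\mathcal L\otimes\mathcal P_0$ has the required properties.

As $\mathcal P$ is flat over $\hat{\mathcal Z}$, the Koszul complex
$$\mathcal P\otimes_{\mathcal O_{X'}}\Lambda^\bullet\mathfrak a'\otimes\mathcal N_v'$$
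is a finite locally projective resolution of $\mathcal E_v$. Apply $\mathcal Hom_{\hat{\mathcal D}}(-,\mathcal E_w)$. The differential becomes zero because $\mathcal I\mathcal E_w=0$. Moreover $\mathcal Hom_{\hat{\mathcal D}}(\mathcal P,\mathcal S)=\mathcal End_{\mathcal D}(\mathcal S)=\mathcal O_{X'}$. This gives the formula.

For equivariance, note that locally $\mathcal P\cong\mathcal S\otimes_{\mathcal O_{X'}}\hat{\mathcal Z}$ as a $\hat{\mathcal Z}$-module, by an isomorphism lifting the identity of $\mathcal S$. So our resolution restricts to the standard Koszul resolution over $\hat{\mathcal Z}$. Our identification is therefore given by the canonical restriction map
$$\mathcal Ext^j_{\mathcal D}(\mathcal E_v,\mathcal E_w)\to\mathcal Ext^j_{\mathcal Z}(\mathcal E_v,\mathcal E_w)=\Lambda^j\mathfrak a'^*\otimes\mathcal Hom_{\mathcal O_{X'}}(\mathcal E_v,\mathcal E_w),$$
which is injective with image $\Lambda^j\mathfrak a'^*\otimes\mathcal Hom_{\mathcal D}(\mathcal E_v,\mathcal E_w)$. This map is equivariant. ∎

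### 5.3 Conclusion

By adjunction and Lemma 4(c),
$$\operatorname{Ext}^q_{\mathcal D}(\mathcal C,\mathcal E_w)=\operatorname{Ext}^q_{U(\mathfrak g)}\big(k,R\Gamma(X,\mathcal E_w)\big)=H^{q-\ell(w)}(\mathfrak g,k).$$
Filter $\mathcal C$ by its truncations. Lemmas 4(b), 5 and 6 give a $G(k)$-equivariant spectral sequence
$$E_2^{m,s}=\bigoplus_{v\in\Omega,\ \ell(v)=s}\operatorname{Ext}^m_{\mathcal D}(\mathcal E_v,\mathcal E_w)\ \Longrightarrow\ H^{m+s-\ell(w)}(\mathfrak g,k).\tag{6}$$

The local-to-global spectral sequence for $\operatorname{Ext}_{\mathcal D}(\mathcal E_v,\mathcal E_w)$ is equivariant, and it degenerates by Lemma 6. So $\operatorname{Ext}^m_{\mathcal D}(\mathcal E_v,\mathcal E_w)$ has an equivariant filtration with quotients
$$H^i\big(X,\Lambda^j(\mathfrak g/\mathfrak u)^*\otimes N_v^*\otimes N_w\big)^{(1)},\qquad i+j=m.$$

The weights of these modules lie in $p(\nu_w-\nu_v)+p\mathbb Z\Phi$. By Lemma 4(a), these cosets are disjoint for distinct $v$. Every differential in (6) changes $s$, so it connects distinct $v$ and must vanish. This proves Theorem C. ∎

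## 6. Proof of Corollary D, and examples

Let $G=GL_n$ and $\rho=(n-1,\dots,1,0)$. Write $n=mp+r$ with $0\le r<p$. The element $w$ sorts the entries of $\rho$ into residue classes modulo $p$, each in decreasing order. Thus $L$ has $r$ blocks of size $m+1$ and $p-r$ blocks of size $m$, in any order we choose. We have $\Omega=\{w\}$. We may take $\lambda=w\cdot0$, so that $N_w=k$.

The map $q:G\times_P\mathfrak u\to\mathfrak g$ has as image the closure of the orbit of Jordan type $(p^m,r)$. This closure is $\mathcal N$. By Mehta and van der Kallen [MK], it is normal and $q$ is a rational resolution in every characteristic: $Rq_*\mathcal O=\mathcal O_{\mathcal N}$.

We now use the Kempf–Lascoux–Weyman method [We, Ch. 5]. The subbundle $G\times_P\mathfrak u\subset X\times\mathfrak g$ has a Koszul resolution with terms $\Lambda^j(\mathfrak g/\mathfrak u)^*\otimes k[\mathfrak g](-j)$. Its differential vanishes over $0\in\mathfrak g$. Hence
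$$\operatorname{Tor}^{k[\mathfrak g]}_i(k[\mathcal N],k)_j=H^{j-i}\big(X,\Lambda^j(\mathfrak g/\mathfrak u)^*\big),$$
and Theorem C gives the stated formula.

If $p\ge n$, then $\mathcal N$ is the nilpotent cone, a complete intersection of codimension $n$. The cohomology then has total dimension $2^n$, as in characteristic zero. So there is no $p$-torsion.

If $p<n$, then $\operatorname{Tor}_1$ has a nonzero weight. Otherwise the ideal of $\mathcal N$ would be generated by torus-invariant polynomials without constant term. These vanish on all strictly upper triangular matrices, yet the regular nilpotent matrix is not in $\mathcal N$. Nonzero weights do not occur in rational homology, so $H_*(\mathfrak{gl}_n(\mathbb Z))$ has $p$-torsion. ∎

**Examples.** The degenerate sums of [vdK, GS, W] in types $A_2$ and $A_3$ come from the terms with $v\neq w$ and $i=j=0$ in Theorem C.

* For $SL_3$ and $p=3$, we have $P=B$, and $\Omega$ consists of $w=1$ and the two elements of length 2. The latter contribute $(k^3)^{(1)}\oplus(k^3)^{*(1)}$ to $H^2$.
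* For $SL_4$ and $p=2$, take $w\rho=(3,1,2,0)$. The other element of $\Omega$ has $v\rho=(2,0,3,1)$. It contributes $H^0(\mathrm{Gr}(2,4),\mathcal O(1))^{(1)}=(\Lambda^2k^4)^{(1)}$ to $H^2$.

In each case the weights are exactly the six degenerate sums.
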